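\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\oo}{\mathcal{O}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Rep}{Rep}
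\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Db}{D^b}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\SD}{SD}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\ev}{ev}

\title{Strange duality and anticanonical curves\\ over del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Strange duality, del Pezzo surfaces, Bridgeland stability, log canonical centers, semi-invariants}
\subjclass[2020]{Primary 14D20, 14J60; Secondary 14F08, 16G20}

\begin{document}

\begin{abstract}
We study Le Potier's strange duality conjecture over del Pezzo surfaces, using stacks of slope-semistable sheaves. In degree at least two, we prove our main result that strange duality holds whenever one of the two classes has rank at least two and discriminant greater than one. The other class may have any rank, including zero, and any discriminant. We obtain a similar result in degree one and deduce corresponding statements for Gieseker moduli spaces. The proof relies on a log Calabi--Yau structure that an anticanonical curve induces on a Bridgeland moduli space, and on the work of Derksen and Weyman on semi-invariants.
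\end{abstract}
\maketitle

\section{Introduction}

For sheaves $E$ and $W$ on a smooth projective surface $X$ with $\chi(E\otimes W)=0$, a basic question is whether
\begin{equation}\label{eq:orth}
H^*(X,E\otimes W)=0.
\end{equation}
When it holds, we call $E$ and $W$ \emph{orthogonal}. Under mild assumptions, the failure of \eqref{eq:orth} is detected by a determinant $\theta(E,W)$, which can be read in two ways:
\begin{itemize}
\item Each $W$ gives a section $\theta_W$ of a line bundle on the moduli of $E$.
\item Each $E$ gives a section $\theta_E$ of a line bundle on the moduli of $W$.
\end{itemize}
Strange duality predicts that these theta functions span both spaces of sections, or equivalently that $\theta$ makes the two spaces dual. We prove this over del Pezzo surfaces, in arbitrary ranks, under a hypothesis on only one of the two classes.

The base field is $\bC$. Tensor products, restrictions, and pullbacks of complexes are derived. Our notation is collected in Table \ref{tab:notation}.

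\begin{table}[h]
\centering
\begin{tabular}{c l}
$X$, $K$, $\kappa$ & del Pezzo surface, its canonical class, its degree $K^2$\\
$C$ & smooth curve in $|-K|$\\
$u,v,w$ & classes in the Grothendieck group $K(X)$\\
$r$, $d$, $\mu$ & rank, degree $-K\cdot c_1$, slope $d/r$\\
$\nu$, $\Delta$ & total slope $c_1/r$, discriminant $\nu^2/2-\ch_2/r$\\
$\Theta_v$ & line bundle with fiber $\det R\Gamma(R\otimes v)^{-1}$ at $R$\\
$\cH^i$ & $i$th cohomology sheaf of a complex
\end{tabular}
\caption{Notation}
\label{tab:notation}
\end{table}

For a class $v$ of positive rank, let $\fM(v)$ be the stack of slope-semistable torsion-free sheaves of class $v$. Let $w$ satisfy $\chi(v\cdot w)=0$, and assume either that $r(w)>0$ and $\mu(v)+\mu(w)>0$, or that $r(w)=0$ and $d(w)>0$. In the second case, $\fM(w)$ denotes the stack of pure one-dimensional sheaves of class $w$ whose subsheaves $W'$ satisfy $\chi(W'\cdot v)\le 0$. These stacks are smooth. The complex $R\Gamma(E\otimes W)$ lies in degrees $0$ and $1$, so its determinant is a section $\theta$ of $\Theta_w\boxtimes\Theta_v$ on $\fM(v)\times\fM(w)$. We call $(v,w)$ \emph{admissible} if this product is non-empty and $\theta$ does not vanish identically on any component, so that the theta locus is a divisor. The section $\theta$ induces the \emph{strange duality map}
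\[
\SD\colon H^0(\fM(w),\Theta_v)^*\to H^0(\fM(v),\Theta_w).
\]

Over curves, strange duality was proved by Belkale \cite{Bel08} and by Marian and Oprea \cite{MO07}. Over $\bP^2$, it was conjectured by Le Potier for Gieseker moduli spaces, see \cite{Dan02}, and the conjecture is stated for del Pezzo surfaces in \cite[Conj.~1.1]{BGJ16}. Danila \cite{Dan02}, Abe \cite{Abe10}, and G\"ottsche and Yuan \cite{GY19} established cases in rank two. In higher rank, Abe \cite{Abe15} treated certain moduli spaces of height zero over $\bP^2$. For sheaves of rank $r$ on $\bP^2$ with $c_1=0$ and $c_2=n$, paired with sheaves on curves of degree $m$, Yuan \cite{Yua21} proved injectivity in one direction, and bijectivity when $n\le r+1$ or $m\le 3$. Over other rational surfaces, she obtained partial results in higher rank \cite{Yua17}, and Goller and Lin \cite{GL22} proved injectivity when one class has rank one and the other is sufficiently positive. Our main result is the following.

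\begin{thm}\label{thm:main}
Let $X$ be a del Pezzo surface with $K^2\ge 2$, and let $(v,w)$ be admissible. If $r(v)\ge 2$ and $\Delta(v)>1$, then $\SD$ is an isomorphism.
\end{thm}

In degree one, the same method gives slightly less.

\begin{thm}\label{thm:deg1}
Let $K^2=1$, and let $(v,w)$ be admissible with $r(v)\ge2$, $\Delta(v)>1$, and $r(w)>0$. Then $\SD$ is injective. It is an isomorphism if $\gcd(r(v),d(v))>1$, or if $r(w)\ge 2$ and $\Delta(w)>1$.
\end{thm}

We do not treat pairs in which neither class has both $r\ge 2$ and $\Delta>1$.

Let $\ell$ be the class of a stable bundle on $C$ of slope $-\mu(v)$. The idea is to consider all the classes $w+k\ell$ together. The proof has three steps.
\begin{enumerate}[Step 1:]
\item We replace $\fM(w)$ by a Bridgeland moduli space $Y(w)$ on which $\Theta_v$ is ample (Propositions \ref{prop:ample} and \ref{prop:compare}).
\item We show that $\bigoplus_k H^0(Y(w+k\ell),\Theta_v)^*$ is a free module over a polynomial ring, whose variables act by adding a bundle on $C$ as a direct summand (Theorem \ref{thm:free}).
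\item We prove strange duality after inverting one variable (Proposition \ref{prop:local}). Freeness then allows us to clear denominators.
\end{enumerate}

The heart of the argument is Step 2. For suitable $k$, restriction to $C$ makes $Y(w+k\ell)$ a log Calabi--Yau variety. We use extensions by bundles on $C$ to show that the loci of objects with such Jordan--H\"older factors are log canonical centers. Sections therefore extend from these loci, much as cusp forms extend from the boundary of a Satake compactification. Step 3 uses the theorem of Derksen and Weyman \cite{DW00}, which Yuan \cite{Yua21} applied to strange duality over $\bP^2$.

For Gieseker moduli spaces, we obtain the following corollary.

\begin{cor}\label{cor:gieseker}
Under the hypotheses of Theorem \ref{thm:main}, strange duality holds for the stacks of Gieseker semistable sheaves with respect to $-K$ in each of the following cases:
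\begin{enumerate}[(a)]
\item $c_1(v)$ is a rational multiple of $K$, and $w$ is arbitrary;
\item $r(w)=1$;
\item $r(w)\ge 2$ and $\Delta(w)>1$.
\end{enumerate}
Case (c) also holds when $K^2=1$.
\end{cor}

The paper is arranged as follows. In \S\ref{sec:prelim}, we collect dimension estimates for sheaves. In \S\ref{sec:bridgeland}, we study the Bridgeland moduli spaces and complete Step 1. We carry out Step 2 in \S\ref{sec:lc} and Step 3 in \S\ref{sec:quiver}. In \S\ref{sec:proof}, we deduce the results above, using a blowup to meet the numerical hypotheses of Steps 2 and 3.

\section{Sheaves over del Pezzo surfaces}\label{sec:prelim}

This section contains the facts about sheaves that we need. For the rest of the paper, $v$ is a class with $r:=r(v)\ge 2$, $\Delta(v)>1$, and $\fM(v)\ne\emptyset$. We set
\[
\mu_0=-\mu(v),\qquad g=\gcd(r,d(v)).
\]
The \emph{slopes} of a sheaf are those of its Harder--Narasimhan factors, with torsion of slope $+\infty$.

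\subsection{Determinant line bundles}

The surface $X$ has a full exceptional collection, so $K(X)$ is a lattice on which the Euler form is unimodular. The associated resolution of the diagonal gives an isomorphism $\det R\Gamma(E\otimes R)^{-1}\cong\Theta_u\boxtimes\Theta_v$ for families of complexes $E$ of class $v$ and $R$ of class $u$. It is compatible with base change and direct sums. If $\chi(u\cdot v)=0$, then $\theta$ is defined wherever $R\Gamma(E\otimes R)$ lies in degrees $0$ and $1$.

By Serre duality,
\begin{equation}\label{eq:skew}
\chi(a,b)-\chi(b,a)=\chi_C(a|_C,b|_C)=r(a)d(b)-r(b)d(a).
\end{equation}
In the same way, for a family $\cR$ of class $u$,
\begin{equation}\label{eq:canonical}
\det\RHom(\cR,\cR)\cong\det\RHom(u,\cR)\otimes\det\RHom(\cR,u)\cong\det\RHom_C(u|_C,\cR|_C).
\end{equation}
For unobstructed moduli, the left side is the canonical bundle.

\subsection{Dimension estimates}

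\begin{lem}\label{lem:window}
If $F$ is slope-semistable and $\mu_0-\kappa\le\mu(F)\le\mu_0$, then $\chi(F\cdot v)<0$.
\end{lem}

\begin{proof}
Let $\xi=\nu(F)+\nu(v)$ and $m=-K\cdot\xi\in[-\kappa,0]$. By Riemann--Roch and the Hodge index theorem,
\[
\frac{\chi(F\cdot v)}{r(F)r}=1+\frac{\xi^2+m}{2}-\Delta(F)-\Delta(v)\le 1+\frac{m(m+\kappa)}{2\kappa}-\Delta(F)-\Delta(v).
\]
This is negative by the Bogomolov inequality.
\end{proof}

Let $\fM^\sharp(v)\supset\fM(v)$ be the stack of torsion-free sheaves of class $v$ whose slopes differ by less than $\kappa$. Such sheaves have $\Ext^2(E,E)=0$, so this stack is smooth of dimension $-\chi(v,v)$.

\begin{lem}\label{lem:codim}
In $\fM^\sharp(v)$, the sheaves that are not slope-stable have codimension $\ge 2$. Those that are not locally free have codimension $\ge r-1$, and those that are not locally free along a given curve have codimension $\ge r$.
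\end{lem}

\begin{proof}
A sheaf that is not slope-stable has a filtration with $n\ge2$ slope-stable factors $E_1,\dots,E_n$ of non-increasing slopes. All $\Ext^2(E_i,E_j)$ vanish, so such extensions have codimension at least $-\sum_{i<j}\chi(E_i,E_j)$. Write $r_i$ and $\Delta_i$ for the invariants of $E_i$. For $i<j$, let $\xi_{ij}=\nu(E_j)-\nu(E_i)$ and $\eta_{ij}=(K\cdot\xi_{ij}-\xi_{ij}^2)/2$. Since $0\le K\cdot\xi_{ij}<\kappa$, the Hodge index theorem gives $\eta_{ij}\ge\max\{0,-\xi_{ij}^2/2\}$. We have
\[
-\chi(E_i,E_j)=r_ir_j(\Delta_i+\Delta_j+\eta_{ij}-1),\qquad
r\Delta(v)=\sum_i r_i\Delta_i-\sum_{i<j}\frac{r_ir_j}{2r}\xi_{ij}^2.
\]
Let $a=r-\max r_i\ge1$. Then $\sum_{i<j}r_ir_j\le ar-1$, and so
\[
-\sum_{i<j}\chi(E_i,E_j)\ge ar\Delta(v)-\sum_{i<j}r_ir_j>1.
\]

If $E^{**}/E$ has length $t$, then $E^{**}$ moves in a stack of dimension $-\chi(v,v)-2rt$, and its quotients of length $t$ form an irreducible variety of dimension $(r+1)t$. This gives the remaining statements.
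\end{proof}

\subsection{Restriction to $C$}

An object whose endomorphisms are scalars is called a \emph{brick}.

\begin{lem}\label{lem:smooth}
Let $R\in\Db(X)$ be a brick with $\Ext^2(R,R)=0$, and assume that $R$ and $R|_C$ have no negative self-extensions. Then restriction to the stack of complexes on $C$ with determinant $\det R|_C$ is smooth at $R$.
\end{lem}

\begin{proof}
The cokernel of $\Ext^1(R,R)\to\Ext^1_C(R|_C,R|_C)$ is $\Ext^2(R,R(K))\cong\bC$. Since $H^1(\oo_X)=0$, the image is the hyperplane of classes of trace zero. This is the tangent space of the target.
\end{proof}

Lemma \ref{lem:codim} applies to all multiples of $v$. Hence a general member $E$ of any component of $\fM(mv)$ is a slope-stable bundle, and $E|_C$ is a general semistable bundle with its determinant. By Atiyah's classification, $E|_C$ is a sum of $mg$ distinct stable bundles.

\section{Orthogonal objects: Bridgeland stability conditions}\label{sec:bridgeland}

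In this section, we describe a moduli space on which $\Theta_v$ is ample and compare it with $\fM(w)$.

\subsection{The category $\cP$}

Let $\beta=\mu_0-\kappa/2$. Let $\cA\subset\Db(X)$ be the heart of complexes in degrees $-1$ and $0$ for which $\cH^0$ has slopes $>\beta$ and $\cH^{-1}$ has slopes $\le\beta$. Define
\[
Z(R)=-\chi(R\cdot v)/r+i\,(d(R)-\beta r(R)).
\]
With $B=K/2-\nu(v)$, we have $-K\cdot B=\beta$, and the real part of $Z(R)$ equals
\[
-\ch_2^B(R)+(\Delta(v)-1+\kappa/8)\,r(R).
\]
Thus, up to rescaling the imaginary part, $(\cA,Z)$ is one of the stability conditions of \cite{AB13}. Let $\cP$ be its category of semistable objects of phase $1/2$:
\[
\cP=\{\,R\in\cA\mid \chi(R\cdot v)=0,\ \chi(I\cdot v)\le0\text{ for all }I\subset R\,\}.
\]
It is an abelian category of finite length. Let $\fY(u)$ be the stack of its objects of class $u$. We use the following known results.
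\begin{enumerate}[(M1)]
\item The stack $\fY(u)$ is of finite type and has a proper good moduli space $Y(u)$, whose closed points are the semisimple objects. Semistable objects of $\cA$ with bounded central charge form a bounded family, and the minimal phase is lower semicontinuous \cite{AHLH23}, \cite[\S\S20--21]{BLM21}.
\item The bundle $\Theta_v$ descends to $Y(u)$, because stabilizers of closed points act trivially on it. It is a positive multiple of the Bayer--Macr\`i class, so it has positive degree on every curve \cite{BM14}, \cite[Thm.~21.25]{BLM21}.
\item \'Etale locally over $Y(u)$, the stack is the quotient of an affine scheme by a reductive group \cite{AHR20}. Hence GIT applies relative to $Y(u)$, and the Hilbert--Mumford criterion is a condition on subobjects, as in \cite{Kin94}. In particular, let $\lambda\colon K(X)\to\bZ$ be linear with $\lambda(u)=0$. Call $R\in\fY(u)$ \emph{$\lambda$-semistable} if $\lambda(I)\le0$ for all subobjects $I$ in $\cP$. These objects form an open substack with a good moduli space projective over $Y(u)$.
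\end{enumerate}

\begin{lem}\label{lem:basic}
Let $E\in\fM(mv)$ be locally free.
\begin{enumerate}[(a)]
\item For $R\in\cA$, the complex $R\Gamma(R\otimes E)$ lies in degrees $0$ and $1$. If $R\in\Db(X)$ is orthogonal to $E$, then its cohomology objects with respect to $\cA$ lie in $\cP$.
\item For $R\in\cP$, the slopes of $\cH^0(R)$ are $>\mu_0$ and those of $\cH^{-1}(R)$ are $<\mu_0-\kappa$. Moreover, $\Hom(\oo_x,R)=0$ for all $x\in X$, and $R$ has Tor-amplitude $[-1,0]$.
\end{enumerate}
\end{lem}

\begin{proof}
The first statement of (a) follows from $\mu_0-\kappa<\beta<\mu_0$. It implies that if $R$ is orthogonal to $E$, then so are its cohomology objects. A subobject $I$ of one of them has $H^0(I\otimes E)=0$, so $\chi(I\cdot v)\le0$.

If the slope bounds in (b) fail, then $R$ has a quotient $F$ or a subobject $F[1]$ with $F$ as in Lemma \ref{lem:window}. Either one violates semistability. Finally, $\oo_x$ has phase $1$, so $\cH^{-2}(R\otimes\oo_x)\cong\Hom(\oo_x,R)=0$.
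\end{proof}

Applying the lemma to $E^{**}$, we see that $\theta$ is defined on all of $\fM(mv)\times\fY(u)$.

Let $J$ be the moduli space of stable bundles of slope $\mu_0$ on $C$, which is a curve of genus one. For $p\in J$, we write $L_p$ for the corresponding bundle and for its pushforward to $X$. Its class in $K(X)$ is $\ell$.

\begin{lem}\label{lem:Lp}
Each $L_p$ is a simple object of $\cP$.
\end{lem}

\begin{proof}
For general $E\in\fM(2v)$, no summand of $E|_C$ is dual to $L_p$. Thus $L_p$ is orthogonal to $E$ and lies in $\cP$. Let $I\subset L_p$ be a nonzero subobject in $\cP$. Then $I$ is a sheaf, and the kernel of the sheaf map $I\to L_p$ is $N=\cH^{-1}(L_p/I)$. If $r(I)>0$, the equation of $C$ gives a nonzero map $I(K)\to N$, contradicting Lemma \ref{lem:basic}(b). Hence $I$ is a subsheaf of $L_p$ of the same slope on $C$, and $I=L_p$.
\end{proof}

Let $\cB\subset\Db(C)$ be the tilt of $\Coh(C)$ at the slope $\beta$. Since $\beta$ is rational, a Fourier--Mukai autoequivalence identifies $\cB$ with $\Coh(C)$, preserving semistability and the order of phases. Over $\bP^2$, the vanishing of $\Ext^2$ in the next lemma is due to Li and Zhao \cite{LZ19}.

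\begin{lem}\label{lem:restrict}
Let $R,R'\in\cP$ be nonzero.
\begin{enumerate}[(a)]
\item The slopes of $\cH^0(R|_C)$ are $\ge\mu_0$, and those of $\cH^{-1}(R|_C)$ are $\le\mu_0-\kappa$. Thus $R|_C$ lies in $\cB$ and corresponds to a vector bundle under $\cB\simeq\Coh(C)$.
\item $\Ext^i(R,R')=0$ for $i\ne0,1$. In particular, $\fY(u)$ is smooth of dimension $-\chi(u,u)$.
\item $\chi(R,\ell)<0$ and $\chi(\ell,R)<0$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem:Lp}, the groups
\[
\Hom(R,L_p)=\Hom_C(\cH^0(R|_C),L_p),\qquad \Hom(L_p,R)=\Hom_C(L_p(K),\cH^{-1}(R|_C))
\]
vanish for all but finitely many $p$. This proves (a).

Restriction $\cP\to\cB$ is exact and kills no nonzero object, so it is faithful. Also, $\Ext^{-1}_C(R'|_C,R|_C)=0$. Therefore $\Hom(R',R(K))$, which is the kernel of $\Hom(R',R)\to\Hom_C(R'|_C,R|_C)$, vanishes. By slopes, $\Hom(R',R(K)[-i])=0$ for $i>0$. Serre duality gives (b).

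The two numbers in (c) are positive multiples of $\mu_0r(R)-d(R)$ and $(\mu_0-\kappa)r(R)-d(R)$. They are negative by Lemma \ref{lem:basic}(b).
\end{proof}

\subsection{The moduli spaces $Y(u)$}

We need an analogue of Faltings' cohomological criterion for semistability \cite{Fal93}. We prove it by a dimension count of the kind used by Le Potier over curves \cite{LP96}. For recent general results on ampleness, see \cite{Proj26}.

\begin{prop}\label{prop:ample}
Every $R\in\cP$ is orthogonal to a general member of some component of $\fM(mv)$, for some $m$. Consequently, $Y(u)$ is projective and $\Theta_v$ is ample.
\end{prop}

\begin{proof}
Fix a bundle $E_0\in\fM(v)$, and let $E$ be general in the component of $\fM(mv)$ containing $E_0^{m}$. It suffices to show that $\Hom(G,R)=0$ for $R$ simple and $m\gg0$, where $G=E^*$.

Let $c>0$ be the minimal phase of $E_0^*\in\cA$. By semicontinuity, the phases of $G$ are $\ge c$. The image $I$ in $\cA$ of a nonzero map $G\to R$ therefore has phases in $[c,1/2]$, and $\operatorname{Im}Z(I)\le\operatorname{Im}Z(R)$. By (M1), such objects $I$ are parametrized by a scheme $S$ of finite type that does not depend on $m$.

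The surjection $\phi\colon G\to I$ induces a surjection $\Ext^1(G,G)\to\Ext^1(G,I)$ by Lemma \ref{lem:basic}(a). Its kernel consists of the first-order deformations of $G$ to which $\phi$ extends. Hence, for fixed $I$, such bundles $G$ have codimension at least
\[
\ext^1(G,I)\ge 1-m\chi(I\cdot v).
\]
This is positive if $I=R$, and it exceeds $m$ otherwise. So a general $G$ has no nonzero map to $R$ once $m\ge\dim S$.

It follows that powers of the sections $\theta_E$ define a morphism from $Y(u)$ to a projective space. It is finite by (M2).
\end{proof}

\begin{cor}\label{cor:extend}
Let $\mathfrak S$ be a normal irreducible stack with a line bundle $\Theta$. Suppose a dense open substack maps to $\fY(u)$, with $\Theta_v$ pulling back to $\Theta$. If $\theta_E$ extends over $\mathfrak S$ for all $m$ and all general $E\in\fM(mv)$, then so does every $s\in H^0(Y(u),\Theta_v)$.
\end{cor}

\begin{proof}
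The rational map to $Y(u)$ is defined at the generic point of each prime divisor. Choose $E$ such that $\theta_E$ does not vanish at the image of this point. Then $s^m/\theta_E$ is regular there, and hence so is $s$.
\end{proof}

The next proof is Mukai's connectedness argument (see \cite[Thm.~4.1]{KLS06}), applied to framed objects.

\begin{prop}\label{prop:irred}
If $\fY(u)$ is non-empty, then it is irreducible. Hence $Y(u)$ is a normal variety.
\end{prop}

\begin{proof}
Let $F$ be a stable bundle of slope $\beta$ on $C$. By Lemma \ref{lem:restrict}(a), $\Omega(R)=\RHom_C(F,R|_C)$ is a faithful exact functor from $\cP$ to vector spaces. Let $N=\dim\Omega(R)$ for $R$ of class $u$. Consider pairs $(R,a\colon\bC^N\to\Omega(R))$ such that $a$ does not factor through $\Omega(I)$ for any proper subobject $I$. They have no nontrivial automorphisms, and they form the relative GIT-semistable locus in a vector bundle over $\fY(u)$. By (M3), their moduli space $M$ is smooth and projective, of pure dimension $n=N^2-\chi(u,u)$. It surjects onto $\fY(u)$.

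Fix a component $M_1$ and a point $(R,a)\in M$. As $(R',a')$ varies in $M_1$, the map
\[
\bC\oplus\RHom(R,R')\to\Hom(\bC^N,\Omega(R')),\qquad (t,f)\mapsto\Omega(f)a-ta',
\]
has shifted cone a complex of vector bundles $\mathcal V_0\to\mathcal V_1$, with $r(\mathcal V_1)-r(\mathcal V_0)=n-1$. Its class in $K(M_1)$ does not depend on $(R,a)$. The fiber of this complex has a kernel exactly when $(R',a')\cong(R,a)$. By the Thom--Porteous formula, $c_n(\mathcal V_1-\mathcal V_0)$ is nonzero if $(R,a)\in M_1$ and zero otherwise. Thus $M=M_1$.
\end{proof}

\subsection{Comparison with moduli of sheaves}

The following lemma controls the objects of $\cP$ that are not semistable sheaves.

\begin{lem}\label{lem:bricks}
Suppose $r(u)\ge0$. Among the bricks in $\fY(u)$, those not in $\fM(u)$ have codimension $\ge2$.
\end{lem}

\begin{proof}
Suppose they contain a prime divisor, with general point $R$. If $R|_C$ were semistable, then $R$ would lie in $\fM(u)$, since it has no zero-dimensional subobjects. So, by Lemma \ref{lem:smooth}, $R|_C$ lies in a Harder--Narasimhan stratum of codimension one. This means that $R|_C=V_1\oplus V_2$, where $V_1,V_2\in\cB$ are stable and $\chi_C(V_2,V_1)=1$. The factor $V_2$ is a vector bundle.

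Since $R\notin\fM(u)$, the last slope Harder--Narasimhan factor $R_2$ of $\cH^0(R)$ is torsion-free of slope $<\mu(u)$. We obtain an exact sequence in $\cA$,
\[
0\to R_1\to R\to R_2\to0.
\]
The sheaf $R_2|_C$ is a quotient of $\cH^0(R|_C)$, so its slope lies in $[\mu(V_2),\mu(u))$. Its numerical class is therefore $x[V_2]+y[R|_C]$ for integers $x\ge1$ and $y\ge0$. If $V_1$ is not a sheaf, then $R_2|_C$ is a quotient of $V_2$ of full rank. If $V_1$ is a sheaf, then comparing ranks gives $y=0$, and $R_2|_C$ is a quotient of $V_2$ of the same slope. In both cases, $R_2|_C\cong V_2$ and $R_1|_C\cong V_1$.

There are now three possibilities for $R_1$. It is a slope-stable sheaf of slope $>\mu(R_2)$, or a pure one-dimensional sheaf of degree one, or an extension of a zero-dimensional sheaf by the shift of a slope-stable sheaf. Using $\Hom(\oo_x,R_1)=0$ in the last case, we find in each case that
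\[
\Hom(R_1,R_2(K))=\Hom(R_1,R_1(K))=0.
\]
Hence $\Ext^2(R,R_1)=0$. Since $\Ext^2(R_2,R_2)=0$ as well, the map $\Ext^1(R,R)\to\Ext^1(R_1,R_2)$ is surjective. It kills the tangent space of the divisor, along which the quotient $R_2$ deforms. So $\ext^1(R_1,R_2)\le1$. By slopes, $\Ext^3(R_1,R_2)=0$, and \eqref{eq:skew} gives
\[
\chi(R_2,R_1)=\chi(R_1,R_2)+1\ge0.
\]
On the other hand, $\Ext^i(R_2,R_1)=0$ for $i\ge2$. As $R$ is a brick, $\Hom(R_2,R_1)=0$ and $\Ext^1(R_2,R_1)\ne0$. Thus $\chi(R_2,R_1)<0$, a contradiction.
\end{proof}

\begin{prop}\label{prop:compare}
Let $(v,w)$ be admissible. Then $\fM(w)\cap\fY(w)$ is dense in both stacks, and
\[
H^0(\fM(w),\Theta_v)\subset H^0(\fM(w)\cap\fY(w),\Theta_v)=H^0(Y(w),\Theta_v).
\]
\end{prop}

\begin{proof}
Density follows from admissibility, Lemma \ref{lem:basic}(a), and Proposition \ref{prop:irred}. Let $\lambda(I)=r(w)d(I)-r(I)d(w)$, and let $\fY^+\subset\fY(w)$ be the $\lambda$-semistable locus. A subobject of a sheaf $W\in\cP$ is an extension of a subsheaf of $W$ by a sheaf with slopes $\le\beta$. Hence $\fM(w)\cap\fY(w)\subset\fY^+$. By (M3), a section of $\Theta_v$ on $\fY^+$ is locally integral over $\oo_{Y(w)}$, so it extends over the smooth stack $\fY(w)$. It remains to show that $\fY^+\setminus\fM(w)$ has codimension $\ge2$.

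An object of $\fY^+$ has a Jordan--H\"older filtration by $\lambda$-stable objects. These are bricks, whose classes $u_1,\dots,u_n$ have rank and degree proportional to those of $w$. If the object is not in $\fM(w)$, then some factor is not in $\fM(u_i)$. Let $\mathfrak F$ be the stack of filtered objects with $\lambda$-stable factors of these classes. It is smooth over $\prod\fY(u_i)$ by Lemma \ref{lem:restrict}(b). By Lemma \ref{lem:bricks}, the locus $\mathfrak F'$ where some factor is not in $\fM(u_i)$ has codimension $\ge2$. Since the factors depend only on the object, $\mathfrak F'$ is a union of fibers of $\mathfrak F\to\fY(w)$. These fibers have dimension at least $\dim\mathfrak F-\dim\fY(w)$, so the image of $\mathfrak F'$ has codimension $\ge2$.
\end{proof}

\section{Extensions by bundles on $C$: log canonical centers}\label{sec:lc}

In this section and the next, $u$ is a class with $\fY(u)\ne\emptyset$. We write $u_k=u+k\ell$ and assume that
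\begin{equation}\label{eq:primitive}
u_k\text{ is primitive for infinitely many }k>0.
\end{equation}
We use the following results of Ambro \cite{Amb03} and Fujino, abbreviating log canonical to lc.

\begin{thm}[{\cite[Thms.~2.2 \& 9.1]{Fuj11}}]\label{thm:lc}
The lc centers of an lc pair $(Y,D)$ are seminormal, and an intersection of lc centers is a union of lc centers. If $Y$ is projective and $\Theta$ is a line bundle with $\Theta-(K_Y+D)$ ample, then every section of $\Theta$ on an lc center extends to $Y$.
\end{thm}

\subsection{Bundles on an elliptic curve}

Let $\Bun$ be the stack of vector bundles on $C$ with a fixed class $\gamma$ in the Grothendieck group of $C$, that is, with fixed rank and determinant. Each bundle $F$ of class $2\gamma$ defines a determinant section $\vartheta_F$ of the line bundle $\det\RHom_C(2\gamma,-)^{-1}$. Let $\fa$ be the base ideal of these sections. Contracting slices like the one below appear in the work of Friedman and Morgan \cite{FM00}.

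\begin{lem}\label{lem:bun}
The pair $(\Bun,\fa^{1/2})$ is lc, and the closure of every unstable Harder--Narasimhan stratum is a union of lc centers.
\end{lem}

\begin{proof}
We work near a bundle $V$ and use induction on its Harder--Narasimhan polygon. If $V$ is semistable, there is a semistable $F$ of class $2\gamma$ that has no stable factor in common with $V$. Then $\vartheta_F(V)\ne0$.

Otherwise, $V=\bigoplus V_i$ with $V_i$ semistable of decreasing slopes. Let $\bC^*$ act on $V_i$ with weight $i$, and take an equivariant miniversal deformation $S$ of $V$ in $\Bun$ \cite[Thm.~1.2]{AHR20}. The nonzero weights on its tangent space come from $\Ext^1(V_i,V_j)$ for $i<j$. They are positive, with sum
\[
N=\sum_{i<j}(j-i)\chi(V_j,V_i).
\]
After shrinking, $S$ is the product of its fixed locus $S_0$ with a representation having these weights. The locus $S_0$ lies in the stratum of $V$, and both are smooth of codimension $\sum_{i<j}\chi(V_j,V_i)$, so we may assume that they coincide. By induction, the pair is lc on $S\setminus S_0$.

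The weight on $\det\RHom(F,V)^{-1}$ is $-2\sum_{i,j}i\,\chi(V_j,V_i)=2N$. Thus each $\vartheta_F$ is homogeneous of degree $2N$ on $S$. Consider the weighted blowup $[(\mathbb A^1\times(S\setminus S_0))/\bC^*]$ of $S$ along $S_0$. On $\mathbb A^1\times(S\setminus S_0)$, the crepant pullback of the pair consists of the divisor $\{0\}\times(S\setminus S_0)$ with coefficient $N-(N-1)=1$, together with $\fa^{1/2}$ on the second factor. This is lc, and the exceptional divisor exhibits $S_0$ as an lc center.
\end{proof}

\subsection{A log Calabi--Yau structure}

\begin{lem}\label{lem:simple}
For $k\gg0$, a general object of $\fY(u_k)$ is simple.
\end{lem}

\begin{proof}
If not, there is a decomposition $u_k=a+b$ into nonzero classes such that a general object is an extension of an object of $\fY(b)$ by one of $\fY(a)$. The stack of such extensions has dimension $\dim\fY(u_k)+\chi(a,b)$, so $\chi(a,b)\ge0$. The direct sum map $Y(a)\times Y(b)\to Y(u_k)$ is dominant, hence surjective.

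Fix a semisimple $R\in\fY(u)$. Since $R\oplus L_p^k$ is in the image, we can write $a=a_0+k_1\ell$ and $b=b_0+k_2\ell$. Here $k_1,k_2\ge0$ have sum $k$, and $a_0$ and $b_0$ are classes of summands of $R$. By Lemma \ref{lem:restrict}(c),
\[
\chi(a,b)=\chi(a_0,b_0)+k_1\chi(\ell,b_0)+k_2\chi(a,\ell)\le\chi(a_0,b_0)-k_2.
\]
Similarly, $\chi(a,b)\le\chi(a_0,b_0)-k_1$. There are finitely many choices of $a_0$ and $b_0$, so $k$ is bounded.
\end{proof}

We call $k$ \emph{good} if $u_k$ is primitive and there are simple objects of classes $u_k$ and $u_{k-1}$. There are infinitely many good $k$. Fix one, and let $Y=Y(u_k)$. Let $Y^j\subset Y$ be the locus of objects with at least $j$ Jordan--H\"older factors of the form $L_p$. It is the image of the finite direct sum map
\begin{equation}\label{eq:sum}
Y(u_{k-j})\times J^j\to Y,
\end{equation}
so it is irreducible or empty.

\begin{prop}\label{prop:centers}
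There is a boundary $D$ such that $(Y,D)$ is lc, $K_Y+D\sim_{\mathbb Q}0$, and every non-empty $Y^j$ with $j\ge1$ is an lc center.
\end{prop}

\begin{proof}
The bricks in $\fY(u_k)$ form a $\bC^*$-gerbe over a smooth, possibly non-separated, algebraic space $M$, and $M\to Y$ is birational. By Lemmas \ref{lem:smooth} and \ref{lem:restrict}, restriction to $C$ is a smooth map from this gerbe to $\Bun$. By \eqref{eq:canonical}, the $\vartheta_F$ pull back to sections of $-2K_M$. Let $\vartheta$ be a general linear combination of them and $D_M=\frac12\operatorname{div}\vartheta$. By Lemma \ref{lem:bun} and Bertini's theorem, $(M,D_M)$ is lc. The closures of the components of the preimages of unstable strata are lc centers.

Since $u_k$ is primitive, we can choose $\lambda$ in (M3) so that $\lambda$-semistable objects are $\lambda$-stable. They form an open subspace $M'\subset M$ that is projective over $Y$. Let $D$ be the pushforward of $D_M|_{M'}$. Then $(Y,D)$ is lc and $2(K_Y+D)\sim0$. The discrepancies of $(M,D_M)$, of its restriction to $M'$, and of $(Y,D)$ are all computed by the same rational pluricanonical form $\vartheta^{-1}$. Hence the closure of the image of an lc center of $M$ is an lc center of $Y$.

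We first treat $Y^1$. Let $R_0\in\fY(u_{k-1})$ and $p\in J$ be general. By Lemma \ref{lem:restrict}(c), there is a non-split extension
\[
0\to R_0\to R\to L_p\to0.
\]
As $R_0$ and $L_p$ are distinct simple objects, $R$ is a brick. By Lemma \ref{lem:restrict}(a) and (c), $R|_C$ is unstable and its last Harder--Narasimhan factor has slope $\mu_0$. Let $\Sigma\subset M$ be the component through $R$ of the preimage of its stratum. Every object in $\Sigma$ has a nonzero map to some $L_{p'}$. So the image of $\Sigma$ lies in $Y^1$, and it contains $R_0\oplus L_p$. There are finitely many such $\Sigma$, so one of them dominates $Y^1$.

Now let $j\ge2$. We may assume that $Y^j\ne Y^{j+1}$. A general point $y\in Y^j$ then has exactly $j$ preimages under the finite birational map $Y(u_{k-1})\times J\to Y^1$, whose source is normal. In a small \'etale neighborhood of $y$, the locus $Y^1$ therefore has $j$ components, and each is an lc center. A point on all of them has at least $j$ preimages, so it lies in $Y^j$. Conversely, since \eqref{eq:sum} is finite, the points of $Y^j$ near $y$ lie on all of them. Thus $Y^j$ is an lc center by Theorem \ref{thm:lc}.
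\end{proof}

\subsection{Freeness}

For $k\in\bZ$, let
\[
V_k=H^0(Y(u_k),\Theta_v),\qquad \Gamma=H^0(J,\Theta_v),\qquad \bB=\bigoplus_kV_k^*.
\]
Here $Y(0)$ is a point, and $V_k=0$ for $k\ll0$. Taking the direct sum with $L_p$ gives maps $V_k\to V_{k-1}\otimes\Gamma$, whose duals make $\bB$ a graded module over the polynomial ring $\Sym\Gamma^*$. For general $E\in\fM(v)$, the section $\theta_E$ vanishes at $g$ distinct points of $J$, so $\dim\Gamma\ge g$.

\begin{thm}\label{thm:free}
The module $\bB$ is free over $\Sym\Gamma^*$.
\end{thm}

\begin{proof}
Let $V_k^\circ$ be the kernel of $V_k\to V_{k-1}\otimes\Gamma$. It consists of the sections that vanish on all objects having a factor $L_p$. Then $\bB/\Gamma^*\bB=\bigoplus(V_k^\circ)^*$, and Nakayama's lemma gives a graded surjection
\begin{equation}\label{eq:generators}
\Sym\Gamma^*\otimes\bigoplus_k(V_k^\circ)^*\to\bB.
\end{equation}

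Let $k$ be good. An element of $V_{k-j}^\circ\otimes\Sym^j\Gamma$ is a section on the source of \eqref{eq:sum}. It vanishes over $Y^{j+1}$, and the other fibers of \eqref{eq:sum} are orbits of the symmetric group, under which it is invariant. It is therefore constant on fibers. By Proposition \ref{prop:centers} and Theorem \ref{thm:lc}, it descends to the seminormal variety $Y^j$ and then extends to $Y$. Filtering $V_k$ by vanishing on the loci $Y^j$, we obtain
\[
\dim V_k\ge\sum_{j\ge0}\dim(V_{k-j}^\circ\otimes\Sym^j\Gamma).
\]
So \eqref{eq:generators} is injective in infinitely many positive degrees. A nonzero graded submodule of a free module is nonzero in all large degrees, so \eqref{eq:generators} is injective.
\end{proof}

\section{Presentations and semi-invariants}\label{sec:quiver}

In this section, we identify a localization of $\bB$. In addition to \eqref{eq:primitive}, we assume that
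\begin{equation}\label{eq:assume}
X\ne\bP^2,\ \bP^1\times\bP^1,\qquad r(u)\ge0,\qquad \theta\not\equiv0\text{ on }\fM(v)\times\fY(u).
\end{equation}
The section $\theta$ defines a graded map
\[
\sd\colon\bB\to\bigoplus_kH^0(\fM(v),\Theta_{u_k}),\qquad \ev_R\mapsto\theta_R,
\]
where $\ev_R$ is evaluation at $R$. We write $\tau_p$ both for $\ev_p\in\Gamma^*$ and for $\theta_{L_p}$. Then $\sd$ commutes with multiplication by $\tau_p$. We call $p$ \emph{general} if $\tau_p$ does not vanish identically on any component of $\fM(v)$.

\subsection{A tilting bundle}

\begin{lem}\label{lem:tilting}
There is a full strong exceptional collection $P_1,\dots,P_n$ of slope-stable bundles with $\mu_0-\kappa<\mu(P_i)<\mu_0$.
\end{lem}

\begin{proof}
A \emph{geometric helix} is a sequence of bundles $(P_i)_{i\in\bZ}$ with $P_{i+n}=P_i(-K)$, such that any $n$ consecutive terms form a full exceptional collection and $\Ext^{>0}(P_i,P_j)=0$ for $i<j$. Every del Pezzo surface has one \cite[Ex.~8.6]{BS10}. Exceptional bundles are slope-stable, with coprime rank and degree \cite[\S1]{KN98}, and the slopes in the helix are non-decreasing by \eqref{eq:skew}. So it suffices to find a geometric helix with no term of slope $\mu_0$.

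If $\kappa\in\{7,8\}$, then $n=12-\kappa<\kappa$. Twisting by a $(-1)$-curve shifts all slopes by one, so some twist avoids $\mu_0$. If $\kappa\le6$, there are full three-block exceptional collections, and these generate geometric helices \cite[Prop.~5.4]{BS10}. By \cite{KN98}, their ranks run through all positive solutions of a Markov-type equation. Repeated mutations make all three ranks larger than the denominator of $\mu_0$.
\end{proof}

Let $T=\bigoplus P_i$. A \emph{presentation} is a map $f\colon P^1\to P^0$ between direct sums of the $P_i$, and its class is $[P^0]-[P^1]$. Let $L$ be a stable bundle on $C$ with slope close to $\mu_0$. Then $\Ext^i(T,L)=0$ for $i\ne0$ and $\Ext^i(L,T)=0$ for $i\ge2$. So $L$ corresponds to an $\End(T)$-module of projective dimension one, and it is the cone of a presentation.

Write $\End(T)$ as a quotient of the path algebra of an acyclic quiver $Q$. The complexes $E$ of class $v$ with $R\Gamma(T\otimes E)$ concentrated in degree one correspond to representations $M_i=H^1(P_i\otimes E)$ of $Q$ that satisfy the relations. Their dimension vector $\mathbf d$ has positive entries by Lemma \ref{lem:window}. Let $\Rep\subset\Rep(Q,\mathbf d)$ be the closed subscheme defined by the relations. Then $\fM(v)$ is open in $[\Rep/\mathrm{GL}_{\mathbf d}]$, and $\Theta_{u_k}$ is given by a character. Let $S_k\subset\bC[\Rep]$ be the corresponding space of semi-invariants. A presentation $f$ of class $u_k$ gives the element $\theta_f(M)=\det M(f)$ of $S_k$. In particular, $\tau_p$ is a function on $\Rep$. Let $U_p=\{\tau_p\ne0\}$.

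\begin{lem}\label{lem:U}
The affine scheme $U_p$ is normal, and bundles in $\fM(v)$ are dense in it. For general $p$, restriction and extension give an injection
\[
H^0(\fM(v),\Theta_{u_k})\to\bC[U_p]_{u_k},
\]
where the subscript denotes semi-invariants.
\end{lem}

\begin{proof}
Let $E\in U_p$. As $E|_C$ is orthogonal to $L_p$, it is a sum $\bigoplus F_j[-j]$, with $F_j$ semistable of slope $\mu(v)$. For $L$ as above, $R\Gamma(L\otimes E)$ lies in degrees $0$ and $1$. Taking $L$ of slope slightly larger and slightly smaller than $\mu_0$ shows that $F_j=0$ for $j\ne0$. Hence $E$ is a bundle near $C$. The torsion of $\cH^0(E)$ and the other cohomology sheaves are then zero-dimensional. Since $R\Gamma(T\otimes E)$ lies in degree one, $E_0=\cH^0(E)$ is torsion-free and $\cH^j(E)=0$ for $j\ne0,1$. Moreover, $E_0$ is slope-semistable because $E_0|_C$ is semistable.

Let $t$ be the length of $\cH^1(E)$. The choices of $E_0$, of $\cH^1(E)$, and of the extension contribute $-\chi(v,v)-2rt$, $t$, and $rt$ to the dimension of the stack. So this locus has dimension at most $-\chi(v,v)-(r-1)t$. On the other hand, $\Ext^i(E,E)=0$ for $i\ge3$, and the versal deformation space is cut out in $\Ext^1(E,E)$ by $\ext^2(E,E)$ equations. It follows that $U_p$ is a local complete intersection and that the locus with given $t$ has codimension $\ge(r-1)t$. The locus $t=0$ is smooth. This proves the lemma when $r\ge3$.

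When $r=2$, the locus $t=1$ may contain a prime divisor $D$. By the same count and Lemma \ref{lem:codim}, its general point is the derived dual of the kernel of a surjection $E_0^*\to\oo_x$, where $E_0$ is a slope-stable bundle and $x\notin C$. Such a point is unobstructed, so $U_p$ is normal. Varying the surjection fibers an open part of $D$ by projective lines. The canonical bundle is trivial on these lines by \eqref{eq:canonical}, so $D$ has degree $-2$ on them by adjunction. The bundle $\Theta_{u_k}$ has degree $-r(u)\le0$ on them. Hence $\Theta_{u_k}(aD)|_D$ has no nonzero sections for $a>0$, and a section on $\fM(v)$ cannot have a pole along $D$.
\end{proof}

\subsection{Strange duality after localization}

Presentations and the determinants $\det M(\tilde f)$ also make sense for the path algebra of an acyclic quiver, with $\tilde f$ a map of projective modules. We use the theorem of Derksen and Weyman \cite[Thm.~1]{DW00} in the following two forms.
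\begin{enumerate}[(DW1)]
\item The semi-invariants on $\Rep(Q,\mathbf d)$ are spanned by the functions $M\mapsto\det M(\tilde f)$.
\item Let $N$ range over the modules of a fixed dimension vector, with standard projective resolutions $\tilde f_N$ such that $M(\tilde f_N)$ is square. Then the functions $N\mapsto\det M(\tilde f_N)$, for $M\in\Rep(Q,\mathbf d)$, span the semi-invariants of their weight.
\end{enumerate}
By (DW1) and reductivity, $S_k$ is spanned by the $\theta_f$ with $f$ of class $u_k$.

\begin{lem}\label{lem:pres}
There is a $k_0$ such that, for $k\ge k_0$, a general element of any space of presentations of class $u_k$ has $\theta_f\ne0$ and has its cone in $\cP$.
\end{lem}

\begin{proof}
By \eqref{eq:assume} and Lemma \ref{lem:U}, we have $\bC[U_p]_u\ne0$ for general $p$. Clearing denominators, we find a presentation $f\colon P^1\to P^0$ of some class $u_{k_0}$ whose cone $R$ is orthogonal to a bundle in $\fM(v)$. The cohomology objects of $R$ with respect to $\cA$ lie in $\cP$. The one in degree $-1$ is a subsheaf of $P^1$, and the one in degree $1$ is the shift of a quotient of $P^0$. Both vanish by Lemmas \ref{lem:basic}(b) and \ref{lem:tilting}, so $R\in\cP$. Adding presentations of $L_p$ gives examples for all $k\ge k_0$. The conditions are open. Finally, two spaces of presentations of the same class differ by summands $P\to P$, and these split off from a general presentation.
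\end{proof}

We now treat sections of $\Theta_v$ as semi-invariants of presentations, in the spirit of \cite{IOTW09}.

\begin{lem}\label{lem:fft}
For $k\ge k_0$, there is a linear surjection $S_k\to V_k^*$ that sends $\theta_f$ to $\ev_R$ whenever the cone $R$ of $f$ lies in $\cP$.
\end{lem}

\begin{proof}
Let $s\in V_k$. By Lemma \ref{lem:pres} and Corollary \ref{cor:extend}, $s$ defines a polynomial $s(f)$ on every space of presentations of class $u_k$. We show that $\theta_f\mapsto s(f)$ is a well-defined linear functional on $S_k$.

Write $\tilde f$ for a lift of $f$ to the path algebra. A general $\tilde f$ is injective, since its kernel is a direct summand and $\theta_f\ne0$. Up to isomorphism and trivial summands, it is then the standard resolution $\tilde f_N$ of its cokernel. The function $N\mapsto s(f_N)$ is a semi-invariant of the weight in (DW2). Hence there are $M_j\in\Rep(Q,\mathbf d)$ and $c_j\in\bC$ such that
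\begin{equation}\label{eq:expand}
s(f)=\sum_jc_j\det M_j(\tilde f)
\end{equation}
for standard resolutions, and therefore for all $\tilde f$. The $M_j$ need not satisfy the relations. We must show that the functional $\Lambda(h)=\sum c_jh(M_j)$ nevertheless kills the semi-invariants of weight $u_k$ in the ideal of $\Rep$.

For a relation $\rho$, let $Q^+$ be obtained by adding to $Q$ an arrow $x$ parallel to $\rho$. It is again acyclic. By reductivity, the semi-invariants in question are spanned by functions $h|_{x=\rho}$, where $\rho$ is a relation and $h$ is a semi-invariant of $Q^+$ that is linear in $x$. By (DW1) for $Q^+$, they are spanned by the functions
\[
M\mapsto\frac{d}{dt}\Big|_{t=0}\det M(F|_{x=t\rho}),
\]
where $F$ is a presentation of class $u_k$ for $Q^+$. The image of $F|_{x=t\rho}$ modulo the relations does not depend on $t$. By \eqref{eq:expand}, $\Lambda$ kills each of these derivatives.

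This defines the map $S_k\to V_k^*$. It is surjective because $\fY(u_k)$ is irreducible and the cones of presentations fill out a non-empty open substack.
\end{proof}

\begin{prop}\label{prop:local}
For general $p$, the map $\sd$ induces an isomorphism
\[
\bB[\tau_p^{-1}]\cong\bigoplus_k\bC[U_p]_{u_k}.
\]
\end{prop}

\begin{proof}
Lemmas \ref{lem:fft} and \ref{lem:U} give maps that commute with $\tau_p$:
\[
\Big(\bigoplus_{k\ge k_0}S_k\Big)[\tau_p^{-1}]\to\bB[\tau_p^{-1}]\to\bigoplus_k\bC[U_p]_{u_k}.
\]
The first is surjective. The composition sends $\theta_f$ to $\theta_f$, so it is bijective.
\end{proof}

\begin{thm}\label{thm:Y}
Assume \eqref{eq:primitive} and \eqref{eq:assume}. Then
\[
\sd\colon H^0(Y(u),\Theta_v)^*\to H^0(\fM(v),\Theta_u)
\]
is injective. If $g\ge2$, it is an isomorphism.
\end{thm}

\begin{proof}
By Theorem \ref{thm:free}, $\bB$ embeds in $\bB[\tau_p^{-1}]$. So $\sd$ is injective in every degree by Proposition \ref{prop:local}.

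If $g\ge2$, choose general $p,p'\in J$ such that $\tau_p,\tau_{p'}\in\Gamma^*$ are linearly independent. Let $x\in H^0(\fM(v),\Theta_u)$. By Proposition \ref{prop:local} and Lemma \ref{lem:U}, for $a\gg0$ there are $b,b'\in\bB$ with $\tau_p^ax=\sd(b)$ and $\tau_{p'}^ax=\sd(b')$. Injectivity gives $\tau_{p'}^ab=\tau_p^ab'$. As $\bB$ is free, $b=\tau_p^ab_0$ for some $b_0\in V_0^*$. Hence $x=\sd(b_0)$.
\end{proof}

\section{Proofs and consequences of the main theorems}\label{sec:proof}

In this section, we prove the results of the introduction. We repeatedly use the following observation: $\SD$ is injective exactly when the $\theta_E$ span $H^0(\fM(w),\Theta_v)$, and it is surjective exactly when the $\theta_W$ span $H^0(\fM(v),\Theta_w)$. The same holds for $\sd$. In each case, it suffices to take $E$ or $W$ in a dense open substack.

\subsection{Degree one}

\begin{proof}[Proof of Theorem \ref{thm:deg1}]
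Since $K$ is primitive and $L_p$ has coprime rank and degree, $\ell$ is primitive. A prime dividing $w+k\ell$ must divide $r(w)>0$, and each such prime excludes at most one residue class of $k$. So $u=w$ satisfies \eqref{eq:primitive}, and it satisfies \eqref{eq:assume} by admissibility. By Theorem \ref{thm:Y}, the $\theta_E$ span $H^0(Y(w),\Theta_v)$. They are regular on $\fM(w)$, so the inclusion in Proposition \ref{prop:compare} is an equality and $\SD=\sd$. This proves injectivity, and bijectivity when $g\ge2$. If $r(w)\ge2$ and $\Delta(w)>1$, exchanging $v$ and $w$ shows that the transpose of $\SD$ is injective as well.
\end{proof}

\subsection{Blowing up a point}

Now let $\kappa\ge2$. Let $\pi\colon\hat X\to X$ be the blowup at a general point $q\in C$, with exceptional curve $e$. Then $\hat X$ is a del Pezzo surface, and we identify $C$ with its strict transform. Choose $0\le j<r$ such that $r$ divides $d(v)+j$, and let
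\[
\hat v=\pi^*v+j[\oo_e(-1)].
\]
Then $\pi_*\hat v=v$, $d(\hat v)=d(v)+j$, and $\Delta(\hat v)=\Delta(v)+j(r-j)/(2r^2)>1$. We mark the objects attached to $(\hat X,\hat v)$ with hats. By the choice of $j$, we have $\hat g=r\ge2$, and $\hat\ell$ is the class of a line bundle on $C$.

\begin{lem}\label{lem:push}
For each $m\ge1$, the functor $R\pi_*$ defines a morphism to $\fM^\sharp(mv)$ on the complement of a closed subset of codimension $\ge2$ in $\fM(m\hat v)$. It is generically smooth, and its image meets every component of $\fM(mv)$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:codim}, we may assume that $\hat E\in\fM(m\hat v)$ is slope-stable and locally free along $e$. The class $K_{\hat X}+e$ is nonzero of degree $2-\kappa\le0$, so $\Ext^2(\hat E,\hat E(-e))=0$. Restriction to $e$ is therefore smooth. Outside codimension two, $\hat E|_e$ is either $\oo^{m(r-j)}\oplus\oo(-1)^{mj}$ or, when $j=0$, $\oo(1)\oplus\oo^{mr-2}\oplus\oo(-1)$. In both cases, $E=R\pi_*\hat E$ is a torsion-free sheaf.

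Saturated subsheaves and torsion-free quotients $F$ of $E$ correspond to those $\hat F$ of $\hat E$, and $d(F)=d(\hat F)+c_1(\hat F)\cdot e$. The splitting type bounds the last term. Thus proper saturated subsheaves of $E$ have slope $<\mu(\hat v)+1$, and proper quotients have slope $>\mu(\hat v)-1$. Since $\kappa\ge2$, we get $E\in\fM^\sharp(mv)$.

The sheaves with the general splitting type are the modifications $\pi^*E\subset\hat E\subset\pi^*E(e)$ given by subspaces of dimension $mj$ in the fiber $E_q$. They form a Grassmann bundle, which gives generic smoothness. If $E$ is general in a component of $\fM(mv)$, then $E|_C$ is general with its determinant, and so is a general modification of $E|_C$ at $q$. Hence $\hat E|_C$ is semistable, and $\hat E\in\fM(m\hat v)$.
\end{proof}

By the projection formula,
\begin{equation}\label{eq:projection}
\theta(\hat E,\pi^*R)=\theta(R\pi_*\hat E,R).
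\end{equation}

\begin{lem}\label{lem:pull}
Let $(v,w)$ be admissible. Then $\pi^*$ embeds $\fY(w)$ as a dense open substack of $\hat\fY(\pi^*w)$, and every section of $\Theta_v$ on $Y(w)$ extends over $\hat\fY(\pi^*w)$.
\end{lem}

\begin{proof}
Let $R\in\cP$. Then $\pi^*R$ has Tor-amplitude $[-1,0]$, so $\cH^{-1}(\pi^*R)$ is torsion-free. Restricting to $C$ and using Lemma \ref{lem:restrict}(a), we see that $\cH^0(\pi^*R)$ has slopes $\ge\mu_0$ and $\cH^{-1}(\pi^*R)$ has slopes $\le\mu_0-\kappa$. The number $\hat\beta=\mu_0-j/r-(\kappa-1)/2$ lies strictly between these bounds, so $\pi^*R\in\hat\cA$. By Proposition \ref{prop:ample} and Lemma \ref{lem:push}, $\pi^*R$ is orthogonal to a bundle in some $\fM(m\hat v)$. Hence $\pi^*R\in\hat\cP$.

Since $\pi^*$ is fully faithful, it is an open immersion of stacks. The image is dense by Proposition \ref{prop:irred}. The last statement follows from Corollary \ref{cor:extend}, Lemma \ref{lem:push}, and \eqref{eq:projection}.
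\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $u=\pi^*w$. We have $c_1(u+k\hat\ell)\cdot e=k$, so $u+k\hat\ell$ is primitive for every prime $k$ not dividing $w$. Thus \eqref{eq:primitive} holds on $\hat X$. So does \eqref{eq:assume}, by admissibility and the two lemmas above. As $\hat g\ge2$, Theorem \ref{thm:Y} shows that the $\theta_{\hat E}$ span $H^0(\hat Y(u),\Theta_{\hat v})$ and that the $\theta_{\hat R}$ span $H^0(\fM(\hat v),\Theta_u)$.

Let $s\in H^0(Y(w),\Theta_v)$. By Lemma \ref{lem:pull}, it extends to $\hat Y(u)$, where it is a linear combination of sections $\theta_{\hat E}$ with $\hat E$ general. By Lemma \ref{lem:push} and \eqref{eq:projection}, $s$ is a linear combination of sections $\theta_E$ with $E\in\fM(v)$. Hence the inclusion in Proposition \ref{prop:compare} is an equality, and $\SD$ is injective.

Let $x\in H^0(\fM(v),\Theta_w)$. By Lemma \ref{lem:codim}, it extends to $\fM^\sharp(v)$. By Lemma \ref{lem:push}, it then pulls back to a section on the smooth stack $\fM(\hat v)$. There it is a linear combination of sections $\theta_{\hat R}$ with $\hat R$ general. By Lemma \ref{lem:pull} and Proposition \ref{prop:compare}, we may take $\hat R=\pi^*W$ with $W\in\fM(w)$. Since $R\pi_*$ dominates every component of $\fM(v)$, equation \eqref{eq:projection} shows that $x$ is a linear combination of the $\theta_W$. Hence $\SD$ is surjective.
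\end{proof}

\subsection{Gieseker moduli spaces}

We finish by passing to the open substacks of Gieseker semistable sheaves. When the theta bundles descend, their sections on these substacks are their sections on the coarse moduli spaces.

\begin{proof}[Proof of Corollary \ref{cor:gieseker}]
We check that neither space of sections changes. For $v$, and for $w$ in case (c), this follows from Lemma \ref{lem:codim}. In case (b), the two stacks for $w$ coincide.

In case (a), let $W\in\fM(w)\cap\fY(w)$. If $r(w)>0$, then each saturated subsheaf $W'$ of the same slope is a subobject in $\cA$, so $\chi(W'\cdot v)\le0$. If $r(w)=0$, this inequality holds for all subsheaves. Since $c_1(v)$ is proportional to $K$, these are the inequalities defining Gieseker semistability. The Gieseker stack therefore lies between $\fM(w)\cap\fY(w)$ and $\fM(w)$. These two stacks have the same sections of $\Theta_v$, by Proposition \ref{prop:compare} and the proof of Theorem \ref{thm:main}.

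The corollary now follows from Theorem \ref{thm:main}, and from Theorem \ref{thm:deg1} when $K^2=1$.
\end{proof}

\end{document}
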